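# SQUARE ROOT RESPONSE, AND ABSENCE OF LINEAR RESPONSE, FOR HÉNON ATTRACTORS.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the SRB measure $\rho_a$ of the Hénon map when $a$ varies in a Benedicks-Carleson set. We show that $a\mapsto\rho_a$ is Hölder continuous with an exponent slightly below $1/2$. We also show that around every parameter of the set, nearly all perturbations of size $\delta$ change $\rho_a$ by at least $\delta$ to a power slightly above $1/2$. Thus, given $r$, and for small enough Jacobian, the average of a typical $C^r$ observable is not differentiable in the sense of Whitney on any positive measure set of these parameters.

## 0 Introduction.

A dynamical system has *linear response* if its SRB measure is a differentiable function of the system. This is true for uniformly hyperbolic attractors [16] and for some partially hyperbolic ones [12], while other partially hyperbolic systems give counterexamples [22]. When stable and unstable manifolds have tangencies, chaotic parameters are interspersed with periodic windows, and ordinary differentiability cannot be expected. Ruelle [17] proposed to ask instead for differentiability in the sense of Whitney, on a large set of parameters.

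In [18] he tested this proposal on unimodal maps of Misiurewicz type. The invariant density has spikes along the critical orbit. Comparing their weights with their speeds, he predicted a response that is $1/2$-Hölder and no better. Baladi, Benedicks and Schnellmann [3] proved the upper bound, up to logarithms, for large sets of unimodal maps. They proved a matching lower bound along certain sequences converging to a Misiurewicz-Thurston parameter. Along topological conjugacy classes the response is differentiable [18], [4]. See [2] for a survey.

Unimodal maps serve here as a model for diffeomorphisms with tangencies, and the basic example of such a diffeomorphism is the Hénon map. For the parameters of Benedicks and Carleson [5] it has a unique SRB measure [7], which describes almost every orbit in the basin [6] and mixes exponentially [8]. Alves, Carvalho and Freitas [1] proved that this measure is continuous on the parameter set. Its differentiability has been investigated numerically [9], and by a nonrigorous argument which predicts singularities of the susceptibility when the stable dimension is small [19]. As far as we know, no modulus of continuity had been established, and Whitney differentiability had been neither proved nor disproved. One obstacle is that the critical point of the interval map is replaced by a Cantor set of critical points, whose contributions might cancel.

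We prove that the response of these attractors has exponent close to $1/2$, from above and from below (Theorem 3). The lower bound holds around every Benedicks-Carleson parameter, outside a set of density zero. It follows that no further exclusion of parameters can restore linear response while keeping positive measure (Corollary 4). The Jacobian has to be small in terms of the smoothness $r$ of the observables; this restriction is discussed in Section 15.

We use no transfer operator. We carry most orbits of one map to orbits of the other, and bound the loss by a *positive* measure which does not depend on the second map. Positivity then replaces the study of cancellations (see Section 5). Comparison of SRB measures by shadowing is used in [12], and for piecewise expanding maps in [11], [14]. Sections 7 and 10 adapt the growth lemma and coupling technique described in [10]. The idea that moving spikes obstruct differentiability comes from [18].

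## 1 Setup.

Let
$$f_a(x,y)=(1-ax^2+y,\;bx),\qquad a\in[a_-,a_+]\subset(1.99,2).$$
Fix $\epsilon\in(0,10^{-3}]$. We take $b>0$ so small that $b^{-\epsilon}\ge5$, and that each $f_a$ maps the rectangle $Q=[-1,1+2b]\times[-2b,2b]$ into itself. On $Q$ we have $\|Df_a\|\le5$ and $|\det Df_a|=b$.

The positive constants $C,c$ may depend on $\epsilon$ and $b$. They do not depend on $a$, except in (C) below and in Sections 12-14, where a base parameter is fixed. For a signed measure $\lambda$ on $Q$ we write
$$\|\lambda\|_{-r}=\sup\{\lambda(A):\|A\|_{C^r({\bf R}^2)}\le1\}.$$

Let $J=[0.45,0.55]$, with normalized Lebesgue measure $m$. A smooth graph $y=g(x)$ in $Q$ is called *flat* if $|g'|,|g''|\le b^{1/2}$. If it lies over $J$, we denote by $m_g$ the measure on it which projects to $m$.

The map $x\mapsto1-ax^2+g(x)$ has derivative $\le-1.7$ on $J$, and its image contains $J$. So the image by $f_a$ of a flat graph over $J$ contains another one, namely the graph of $b$ times the inverse of this map. This graph transform multiplies $C^1$ distances by $O(b)$, hence by at most $b^{1/2}$. Its fixed point $g_a$ is a piece of the unstable manifold $W$ of the saddle near $(1/2,0)$. It depends smoothly on $a$, and $\|g_{\hat a}-g_a\|_{C^1}\le|\hat a-a|$.

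For $u\in J$ put
$$z_j(u)=f_a^j(u,g_a(u)),\qquad U_j=\partial_uz_j,\qquad \mu_{a,n}=(z_n)_*m,$$
and let $x_j$ be the first coordinate of $z_j$. The *drop* of the orbit is
$$D_n(u)=\max_{0\le j\le k\le n}\frac{|U_j(u)|}{|U_k(u)|}\ \ge1 .$$

## 2 The Benedicks-Carleson parameters.

We recall what we need from [5], [7], [8]; see also [15], [20], [21] and the summary in [1]. The construction involves constants chosen in the following order: a small recurrence exponent $\alpha$, the width $\delta_0$ of the critical strip, an interval $[a_-,a_+]$ close to $2$, and finally $b$. For every small $b$ it gives a set $K\subset[a_-,a_+]$ of positive Lebesgue measure. We take $\alpha$ and $b$ small enough in terms of $\epsilon$. Then the following hold for every $a\in K$.

**(A)** *There is a unique SRB measure $\rho_a$, and the orbit of $z_0(u)$ is distributed according to $\rho_a$ for $m$-almost every $u$.*

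**(B)** *For almost every $u$ there are times $0=T_0<T_1<\cdots$ and intervals $\omega_0\supset\omega_1\supset\cdots\ni u$. For each $i$ the $\omega_i$ partition $J$ (mod 0), and $T_i,T_{i+1}$ are constant on $\omega_i$. The arc $z_{T_i}(\omega_i)$, called a* standard segment*, is a flat graph of length $\ell_i\le1$, and $\ell_0\ge c$. Furthermore:*

*(B1) $T_{i+1}-T_i\le C(1+\log(1/\ell_i))$, and $|U_{T_{i+1}}|$ varies on $\omega_i$ by at most a factor $C$.*

*(B2) The arc $z_{T_{i+1}}(\omega_i)$ has length $\ge c\,\ell_i^{\epsilon}$. Among the standard segments into which it is cut, those of length $\le l$ have total length $\le Cl^{1-\epsilon}$. These two constants depend only on $\epsilon,\alpha,\delta_0$.*

*(B3) $|U_j|\le Ce^{-c(T_i-j)}|U_{T_i}|$ for $j\le T_i$, and $|U_j|\le C\ell_i^{-1-\epsilon}|U_k|$ for $T_i\le j\le k\le T_{i+1}$.*

**(C)** *There are $u_0$ in the interior of $J$ and a vector $w_0$ such that, at $u=u_0$ and with $w_j=Df_a^j(z_0)w_0$:*

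*(C1) $|U_j|\le Cb^{j/2}$.*

*(C2) $|w_j|\ge ce^{j/2}$, and $|w_j|\le Ce^{\epsilon k}|w_k|$ for $j\le k$.*

*(C3) $|\partial_az_k|\ge ce^{-\epsilon k}|w_k|$ for all large $k$.*

Statement (B) is the usual subdivision of $W$ by itineraries. Since we have repackaged it, we explain how it is read off from the references.

A free segment of $W$ which meets the strip $|x|<\delta_0$ has one binding critical point. The strip is cut into intervals $I_{\nu j}$ of length $\asymp e^{-\nu}/\nu^2$, at distance $\asymp e^{-\nu}$ from this point. The rest of the $x$-axis is cut into intervals of length $\asymp\delta_0$. A standard segment is a free segment which lies over one of these intervals and within three adjacent ones. The time $T_{i+1}$ is the first after $T_i$ at which the image of $\omega_i$ is free and no longer fits in three adjacent intervals. The known estimates are:

(i) Free segments are flat.

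(ii) Backward iterates contract the tangent vector at a free point exponentially, with constants independent of $a,b$.

(iii) At free times, distortion is bounded on points with the same itinerary.

(iv) A return to $I_{\nu j}$ starts a bound period of length $O(\nu)$. Between any two times of this period the tangent vector is reduced by at most a factor $Ce^{(1+\epsilon)\nu}$. At its end, a segment of the size of $I_{\nu j}$ has length $\ge e^{-\epsilon\nu}$.

By (ii), the image of $\omega_i$ has length $\ge c\,e^{c(t-T_i)}\ell_i$ at each free time $t\in[T_i,T_{i+1}]$. So all its returns before $T_{i+1}$ have $e^{-\nu}\ge c\ell_i$. Together with (i)-(iv) and the sizes of the $I_{\nu j}$, this gives (B1)-(B3).

In (C), $z_0(u_0)$ is a preimage of the first critical point on $W$. Property (C1) says that $W$ is tangent there to the contracted direction. Property (C2) is the Collet-Eckmann condition, together with the bound on losses of derivative that comes from the recurrence condition $e^{-\alpha k}$. Property (C3) is the comparison of parameter and phase derivatives ([5], Section 8; [20], Section 6). [By (C1), the choice of a smooth continuation of the critical point inside $W$ is immaterial].

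## 3 Theorem.

*Let $0<\epsilon\le10^{-3}$, and let $K$ be as in Section 2.*

*(a) For all $a,\hat a\in K$,*
$$\|\rho_{\hat a}-\rho_a\|_{-1}\le C|\hat a-a|^{1/2-23\epsilon}.$$

*(b) Let $a\in K$ and let $r\ge1$ be an integer. For all small enough $\delta$,*
$$\|\rho_{\hat a}-\rho_a\|_{-r}\ge\delta^{1/2+250r\epsilon}$$
*for all $\hat a\in K\cap[a-\delta,a+\delta]$ outside a set of Lebesgue measure at most $\delta^{1+\epsilon}$.*

## 4 Corollary (absence of linear response).

*Let $r\ge1$ be an integer, and take $\epsilon$ so small that $\beta=\frac12+1001r\epsilon<1$. There is a prevalent, hence dense, set of observables $A\in C^r(Q)$ with the following property. For almost every $a\in K$, the set*
$$\{\hat a\in K:\ |\rho_{\hat a}(A)-\rho_a(A)|\le|\hat a-a|^\beta\}$$
*has Lebesgue density zero at $a$. In particular, there is no subset of $K$ of positive measure on which $a\mapsto\rho_a(A)$ is Lipschitz, or differentiable in the sense of Whitney.*

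[Prevalence is the notion of "almost every" of [13]].

## 5 Analysis.

Here is an informal outline of the proof. An orbit which passes at distance $d$ from a critical point has drop about $1/d$. It survives a change of parameter of size $\delta$ if $\delta\ll d^2$, and its weight then changes by a relative amount $\delta/d^2$. Orbits with drop $1/d$ have total mass about $d$. So, in going from $a$ to $\hat a$, we lose a positive measure ${\cal E}$ of mass about $\delta^{1/2}$. This gives (a). The measure ${\cal E}$ depends on $a$ and $\delta$, but not on $\hat a$.

Now consider the orbits of $f_{\hat a}$ which pass within $(\delta s)^{1/2}$ of one critical point, where $s$ is a small power of $\delta$. Their drop is so large that they are not continuations of surviving orbits. They are therefore a net gain for $\rho_{\hat a}$. At a suitable time they form a lump of mass $\delta^{1/2}s^{1/2}$ and diameter $s^2$. As $\hat a$ varies, the lump travels a distance $s$, and so takes $1/s$ disjoint positions. To cancel it in all these positions, ${\cal E}$ would need mass $\delta^{1/2}s^{-1/2}$, which is more than it has. This gives (b).

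## 6 Lemma (linear estimates).

*Let $M_0,\dots,M_{n-1}$ be $2\times2$ matrices with $\|M_j\|\le5$ and $|\det M_j|=b$. Let $U_0\ne0$, $U_{j+1}=M_jU_j$, and $D=\max_{j\le k\le n}|U_j|/|U_k|$.*

*(a) For $j\le k$ we have $\|M_{k-1}\cdots M_j\|\le CD^{1+\epsilon}|U_k|/|U_j|$.*

*(b) Suppose ${\rm dist}(V_0,{\bf R}U_0)\le1$, $|V_{j+1}-M_jV_j|\le1$ for all $j$, and $V_n\perp U_n$. Then $|V_n|\le CD^\epsilon$, and $|V_j|\le CnD^{1+\epsilon}$ for all $j$.*

*(c) Suppose $|\dot U_0|\le E|U_0|$, and $|\dot U_{j+1}-M_j\dot U_j|\le E|U_j|$ for all $j$. Then $|\dot U_k|\le CnD^{1+\epsilon}E|U_k|$ for all $k$.*

Use orthonormal frames with first vectors $U_j/|U_j|$. Then $M_j$ is upper triangular, with diagonal entries $|U_{j+1}|/|U_j|$ and $\pm b|U_j|/|U_{j+1}|$. The second diagonal entry of $M_{k-1}\cdots M_j$ has modulus
$$\theta_{kj}=b^{k-j}|U_j|/|U_k|\le\min(5^{k-j},\,b^{k-j}D).$$
Use the first bound when $b^{k-j}D\ge1$, and the second otherwise. Since $5\le b^{-\epsilon}$, we get
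$$\sum_{j\le k}\theta_{kj}\le CD^\epsilon,\qquad\sum_{k\ge j}\theta_{kj}\le CD^\epsilon.\tag{1}$$

(a) The off-diagonal entry of the product is at most
$$5\sum_{i=j}^{k-1}\frac{|U_k|}{|U_{i+1}|}\theta_{ij}\le5D\frac{|U_k|}{|U_j|}\sum_{i\ge j}\theta_{ij}.$$
Also $\theta_{kj}\le D\theta_{kj}|U_k|/|U_j|$. Now apply (1).

(b) The second component of $V_k$ is at most $\sum_{j\le k}\theta_{kj}\le CD^\epsilon$. The first component vanishes for $k=n$. Solving backward, we find that the first component of $V_j$ is at most $\sum_{k=j}^{n-1}(|U_j|/|U_{k+1}|)\,CD^\epsilon\le CnD^{1+\epsilon}$.

(c) Sum the contributions of the errors, using (a) and $|U_j|\le(5/b)|U_{j+1}|$. ∎

Apply (c) to $\dot U_j=\partial_uU_j$, with $E=C\max_j|U_j|\le CD_n|U_n|$. We obtain
$$|\partial_uU_n|\le CnD_n^{2+\epsilon}|U_n|^2.\tag{2}$$
This holds for any $a\in[a_-,a_+]$, and with any flat graph in place of $g_a$.

## 7 Lemma (large drops are rare).

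Let $a\in K$. For an integer $t\ge0$, let ${\cal F}_t$ be the partition of $J$ into the intervals $\omega_i$ with $T_i\le t<T_{i+1}$. Write $\ell(t)=\ell_i$ on such an interval. The partitions ${\cal F}_t$ become finer as $t$ increases.

*(a) We have $m\{\ell(t)\le l\}\le Cl^{1-3\epsilon}$.*

*(b) We have $D_n\le C\max_{t\le n}\ell(t)^{-1-\epsilon}$, and $\int D_n^{1-5\epsilon}dm\le Cn$ for $n\ge1$.*

*(c) There is $l_1>0$ such that $m\{\ell(t)\ge l_1\}\ge\frac12$ for all $t$, and such that the following holds. If $\ell(t)\ge\eta$ on $\omega\in{\cal F}_t$, and $t'\ge t+C\log(1/\eta)$, then $\ell(t')\ge l_1$ on at least half of $\omega$.*

By (B1) and (B2), the conditional probability on $\omega_i$ that $\ell_{i+1}\le l$ is at most $Cl^{1-\epsilon}\ell_i^{-\epsilon}$. Hence
$${\bf E}\,[\ell_{i+1}^{-(1-2\epsilon)}\mid\omega_i]\le C\ell_i^{-\epsilon}.$$
By (B1) we may choose $\kappa>0$ with $e^{\kappa(T_{i+1}-T_i)}\le C\ell_i^{-\epsilon}$. For $T_i\le t<T_{i+1}$ put $Z_t=\ell_i^{-(1-2\epsilon)}e^{-\kappa(t-T_i)}$. Then
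$$c\,\ell(t)^{-(1-3\epsilon)}\le Z_t\le\ell(t)^{-1}.$$
If $t+1<T_{i+1}$, then $Z_{t+1}=e^{-\kappa}Z_t$. If $t+1=T_{i+1}$, the conditional mean of $Z_{t+1}$ is at most $C\ell_i^{-\epsilon}$, and this is $\le e^{-\kappa}Z_t+C'$ because $\epsilon<1-3\epsilon$. Iterating, we get
$${\bf E}\,[Z_{t'}\mid{\cal F}_t]\le e^{-\kappa(t'-t)}Z_t+C,\qquad{\bf E}\,Z_t\le C.$$
Markov's inequality gives (a) and (c). The first bound in (b) follows from the two inequalities of (B3). It implies $D_n^{1-5\epsilon}\le C\sum_{t\le n}Z_t$, whence the second bound. ∎

## 8 Lemma (transport of orbits).

*Let $a\in K$, $0<\delta<1$ and $n\ge1$. There is a positive measure ${\cal E}$ on $Q$, depending only on $a,\delta,n$, which has mass*
$${\cal E}(Q)\le Cn^2\delta^{1/2-3\epsilon}\tag{3}$$
*and the following property. Let $\hat a\in[a_-,a_+]$ with $|\hat a-a|\le\delta$, and let $g$ be a flat graph over $J$ with $\|g-g_a\|_{C^1}\le\delta$. Write $\hat z_j(u)=f_{\hat a}^j(u,g(u))$, and let $\hat D_n$ be the drop of this orbit. Then, for every Lipschitz function $A\ge0$,*
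$$\int A(\hat z_n)\,dm\ \ge\ \mu_{a,n}(A)-{\cal E}(A)-C\delta^{1-\epsilon}{\rm Lip}\,A+\int_{\{\hat D_n>\delta^{-1/2}\}}A(\hat z_n)\,dm.\tag{4}$$
*In particular,*
$$\|(f_{\hat a}^n)_*m_g-\mu_{a,n}\|_{-1}\le Cn^2\delta^{1/2-3\epsilon}.\tag{5}$$

With a large constant $C_1$, put
$$\chi(u)=C_1n^2\delta D_n(u)^{2+2\epsilon},\qquad G=\{u\in J:\ \chi(u)\le1,\ {\rm dist}(u,\partial J)\ge\delta^{1/2}\}.$$
Let ${\cal E}$ be the image by $z_n$ of the measure $(\chi1_G+1_{J\setminus G})\,m$. Since $\min(1,\chi)\le\chi^{1/2-3\epsilon}$ and $(1+\epsilon)(1-6\epsilon)\le1-5\epsilon$, Lemma 7(b) gives (3).

Interpolate linearly between $(a,g_a)$ and $(\hat a,g)$, with a parameter $s\in[0,1]$. This defines $z_j(u,s)$ and $U_j(u,s)$. We move $u$ according to the differential equation
$$\frac{du}{ds}=\xi(u,s),\qquad\xi=-\frac{\langle\partial_sz_n,U_n\rangle}{|U_n|^2},$$
so that the endpoint $z_n$ moves perpendicularly to its curve. Below, $d/ds=\partial_s+\xi\partial_u$.

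Start at a point $u\in G$, and write $D=D_n(u)$ and $\chi=\chi(u)$ for the initial values. Follow the solution as long as it stays in $J$ and its drop is at most $2D$. The velocities $V_j=\partial_sz_j+\xi U_j$ satisfy
$${\rm dist}(V_0,{\bf R}U_0)\le\delta,\qquad|V_{j+1}-Df\,V_j|\le2\delta,\qquad V_n\perp U_n.$$
By Lemma 6(b),
$$|V_n|\le C\delta D^\epsilon,\qquad|V_j|\le Cn\delta D^{1+\epsilon}.\tag{6}$$
Since $\xi$ is the first coordinate of $V_0$, we get $|\xi|\le C(\delta\chi/C_1)^{1/2}<\delta^{1/2}$ when $C_1$ is large.

Next apply Lemma 6(c) to $\dot U_j=dU_j/ds$, with $E=C(\delta+\max_j|V_j|)$. For large $C_1$ and all $k\le n$,
$$\Big|\frac d{ds}\log|U_k|\Big|\le Cn^2\delta D^{2+2\epsilon}\le\frac\chi{10}.\tag{7}$$
So the drop grows by at most a factor $e^{1/5}<2$, and the solution does not reach $\partial J$. It therefore exists up to $s=1$. Call its final value $h(u)$. By uniqueness for the differential equation, $h$ is injective on $G$.

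To estimate $h'$, note that $dU_n/ds=\partial_uV_n-(\partial_u\xi)U_n$. Differentiating $\langle V_n,U_n\rangle=0$ with respect to $u$, we find
$$\partial_u\xi=-\frac d{ds}\log|U_n|-\frac{\langle V_n,\partial_uU_n\rangle}{|U_n|^2}.$$
By (2), (6) and (7), $|\partial_u\xi|\le\chi/5$ for large $C_1$. Hence $h'(u)\ge1-\chi(u)$.

On $G$ we have $2D\le\delta^{-1/2}$ if $C_1\ge4$. So $\hat D_n\le\delta^{-1/2}$ on $h(G)$, and (6) gives $|\hat z_n(h(u))-z_n(u)|\le C\delta^{1-\epsilon}$. Changing variables,
$$\int_{h(G)}A(\hat z_n)\,dm\ge\int_G(1-\chi)A(z_n)\,dm-C\delta^{1-\epsilon}{\rm Lip}\,A.$$
The integral on the right equals $\mu_{a,n}(A)-{\cal E}(A)$. Since $h(G)$ is disjoint from $\{\hat D_n>\delta^{-1/2}\}$, we obtain (4). Applying (4) to $\sup|A|\pm A$ gives (5). ∎

## 9 Lemma (returns near the local unstable manifold).

*Let $a\in K$ and $0<\eta<1/2$. There is an integer $q=q(\eta)\le C\log(1/\eta)$ with the following property. Each $\omega\in{\cal F}_t$ with $\ell(t)\ge l_1$ contains an interval $I$ which $z_{t+q}$ maps diffeomorphically onto a flat graph $g$ over $J$, with $\|g-g_a\|_{C^1}\le\eta$. For a constant $c_1>0$, the function*
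$$\psi_\omega=c_1\eta^{2\epsilon}m(\omega)\,|\partial_ux_{t+q}|\,1_I$$
*satisfies*
$$0\le\psi_\omega\le1,\qquad(z_{t+q})_*(\psi_\omega m)=c_1\eta^{2\epsilon}m(\omega)\,m_g.$$

By (B2) there is $l_0>0$, independent of $a,b$, such that a standard segment of length $<l_0$ produces one at least twice as long at the next subdivision. So, by (B1), a standard segment of length $\ge l_1$ produces one of length $\ge l_0$ in bounded time.

The map $x\mapsto1-2x^2$ is conjugate to the full tent map. There are therefore an iterate of this map, and finitely many compact intervals which it sends diffeomorphically onto $[0.4,0.6]$, such that every subinterval of $[-1,1]$ of length $l_0/2$ contains one of them. We may assume $(a,b)$ close to $(2,0)$ in terms of $l_0$. Then the same iterate of $f_a$ sends every flat graph of length $\ge l_0$ to a curve containing a flat graph over $J$. [The second coordinate of the image is $O(b)$ in $C^2$].

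Thus, if $\omega=\omega_i$, the curve $z_{T_i+t'}(\omega)$ contains a flat graph over $J$ for some $t'$ bounded by a constant integer $q_0$. Let $j$ be the least integer with $b^{j/2}\le\eta$, and put $q=q_0+j$. At least $j$ steps of the graph transform remain before time $t+q$, and this gives $I$ and $g$.

Finally $5^j\le5\eta^{-2\epsilon}$. By (B1) we have $t-T_i\le C$, and $|U_{T_i}|\le C/m(\omega)$ on $\omega$. So $|U_{t+q}|\le C\eta^{-2\epsilon}/m(\omega)$, and $\psi_\omega\le1$ for small $c_1$. The last formula is a change of variable. ∎

## 10 Proposition (speed of convergence).

*For $a\in K$ and $n\ge1$,*
$$\|\mu_{a,n}-\rho_a\|_{-1}\le Cn^{-1/(10\epsilon)}.$$

We show that $\mu_{a,n}$ and $\mu_{a,n+1}$ are close to the same measure. Let $n$ be large, let $\|A\|_{C^1}\le1$, and put
$$\eta=n^{-1/(3\epsilon)},\qquad p=\tfrac12c_1\eta^{2\epsilon}=\tfrac12c_1n^{-2/3},\qquad L=\lceil\log^2n\rceil,\qquad N=\lfloor n^{5/6}\rfloor.$$
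Fix $t_0\in\{0,1\}$ and write $t_k=t_0+2kL$.

For $0\le k<N$ we define a function $\psi_k:J\to[0,1]$ with mean $p$ on each $\omega\in{\cal F}_{t_k}$. If $\ell(t_k)<\eta$ on $\omega$, we set $\psi_k=p$ there. Otherwise, by Lemma 7(c), at least half of $\omega$ consists of intervals $\omega'\in{\cal F}_{t_k+L-q}$ to which Lemma 9 applies. We let $\psi_k$ be the sum of the $\psi_{\omega'}$, multiplied by the constant $\le1$ which makes its mean on $\omega$ equal to $p$. In this second case, Lemma 9 and (5) give
$$\int_\omega\psi_k\,A(z_{n+t_0})\,dm=p\,m(\omega)\big[\mu_{a,n-(2k+1)L}(A)+O(n^2\eta^{1/3})\big].\tag{8}$$

Let $\bar\psi_k={\bf E}\,[\psi_k\mid{\cal F}_{t_{k+1}}]$. We claim that
$$\int|\psi_k-\bar\psi_k|\,dm\le Cn\eta^{1/2}.\tag{9}$$
Discard the intervals of ${\cal F}_{t_{k+1}}$ on which $\ell(t)<\eta$ for some $t\le t_{k+1}$. By Lemma 7(a), their total measure is at most $Cn\eta^{1/2}$.

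Let $\omega''=\omega_i$ be one of the remaining intervals. On it, $D_{t_k+L}\le C\eta^{-2}$. By (B1), $T_i\ge t_{k+1}-L/2$. So, by (B3), the arc $z_{t_k+L}(\omega'')$ has length at most $\sigma=Ce^{-cL/2}$, which is smaller than any negative power of $n$ for large $n$. There are three cases.

- If $\omega''$ meets none of the intervals $I$ of Lemma 9, then $\psi_k=0$ on it.
- If $\omega''\subset I$, then by (2) and flatness, $\log\psi_k$ varies on $\omega''$ by at most $Cn\eta^{-6}\sigma\le\eta$.
- If $\omega''$ contains an endpoint of $I\subset\omega'$, the formula for $\psi_{\omega'}$ gives $\int_{\omega''}\psi_k\,dm\le C\sigma m(\omega')$. There are at most two such $\omega''$ in each $\omega'$.

This proves (9).

The function $\Pi_k=\prod_{i<k}(1-\bar\psi_i)$ is constant on the intervals of ${\cal F}_{t_k}$, and has integral $(1-p)^k$. We have
$$1=\sum_{k<N}\Pi_k\bar\psi_k+\Pi_N,\qquad(1-p)^N\le e^{-cn^{1/6}}.$$
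Multiply the identity by $A(z_{n+t_0})$ and integrate. Use (9) to replace $\bar\psi_k$ by $\psi_k$, then use (8), and Lemma 7(a) for the intervals with $\ell(t_k)<\eta$. The result is
$$\mu_{a,n+t_0}(A)=\sum_{k<N}p(1-p)^k\mu_{a,n-(2k+1)L}(A)+O(n^2\eta^{1/3}).$$
The sum does not depend on $t_0$. Hence $\|\mu_{a,n+1}-\mu_{a,n}\|_{-1}\le Cn^{2-1/(9\epsilon)}$. So $\mu_{a,n}$ converges, with error at most $Cn^{3-1/(9\epsilon)}\le Cn^{-1/(10\epsilon)}$. By (A), the limit is $\rho_a$. ∎

## 11 The upper bound (proof of Theorem 3(a)).

Given $\delta\in(0,1)$, we use from now on the time
$$n=\lceil\delta^{-10\epsilon}\rceil.$$
By Proposition 10 and (3), for every $a\in K$,
$$\|\mu_{a,n}-\rho_a\|_{-1}\le C\delta,\qquad{\cal E}(Q)\le C\delta^{1/2-23\epsilon}.\tag{10}$$
Take $\delta=|\hat a-a|$, and apply (5) with $g=g_{\hat a}$. This gives $\|\mu_{\hat a,n}-\mu_{a,n}\|_{-1}\le C\delta^{1/2-23\epsilon}$. The first bound in (10), at $a$ and at $\hat a$, concludes the proof. ∎

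## 12 Lemma (a moving spike).

*Let $a\in K$, and let $\delta$ be small. There are a point $z_*$ and a vector $v$, with $|v|\ge c\,\delta^{-1+102\epsilon}$, such that the following holds for every $\hat a\in K$ with $|\hat a-a|\le\delta$. Write $\hat z_j(u)=f_{\hat a}^j(u,g_{\hat a}(u))$, and let $\hat D_n$ be the drop of this orbit. Then*
$$m\big\{u:\ \hat D_n(u)>\delta^{-1/2},\ \ |\hat z_n(u)-z_*-(\hat a-a)v|\le\delta^{187\epsilon}\big\}\ge c\,\delta^{1/2+53\epsilon}.$$

In this proof $z_j$, $U_j$ and $\partial_az_j$ are evaluated at the parameter $a$ and the point $u_0$ of (C). Put
$$d=\delta^{1/2+50\epsilon},\qquad H=\delta^{-3\epsilon}.$$
Let $k$ be the first integer with $|w_k|\ge\delta^{-1+100\epsilon}$. Then $|w_j|\le5\delta^{-1+100\epsilon}$ for $j\le k$. By (C2) and $\|Df\|\le5$,
$$\tfrac12\log(1/\delta)\le k\le2\log(1/\delta)+C.$$
We take $z_*=z_k$ and $v=\partial_az_k$. The bound on $|v|$ follows from (C3).

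By (C2), the sequence $w_0,\dots,w_k$ has drop at most $C\delta^{-2\epsilon}$. Lemma 6(a) and $\sum_j|w_j|^{-1}<\infty$ give, for $j\le i\le k$,
$$\|Df_a^{i-j}(z_j)\|\le CH\frac{|w_i|}{|w_j|},\qquad|\partial_az_i|\le CH|w_i|.\tag{11}$$

Let $g$ be a flat graph over $J$ with $\|g-g_{\hat a}\|_{C^1}\le d^2$, and let $|x-u_0|\le d$. We study the orbit $\zeta_j=f_{\hat a}^j(x,g(x))$.

*Position at time $k$.* Write
$$\zeta_j=z_j+(x-u_0)U_j+(\hat a-a)\partial_az_j+R_j.$$
Taylor's formula gives $|R_0|\le Cd^2$ and
$$|R_{j+1}-Df_a(z_j)R_j|\le C(|\zeta_j-z_j|^2+\delta^2).$$
We show by induction that $|R_i|\le H^4d^2|w_i|$ for $i\le k$. If this holds for $j<i$, then (C1), (11) and $H^4d^2\le\delta$ give $|\zeta_j-z_j|\le C(d+H\delta|w_j|)$. Using (11) again, and $\delta^2|w_j|\le5d^2$, we get
$$|R_i|\le CH|w_i|\Big(d^2+\sum_{j<i}\frac{d^2+H^2\delta^2|w_j|^2}{|w_j|}\Big)\le CkH^3d^2|w_i|.$$
Since $Ck\le H$ for small $\delta$, the induction is complete. In particular $|R_k|\le5\delta^{188\epsilon}$. Also $|(x-u_0)U_k|\le Cd$. Therefore
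$$|\zeta_k-z_*-(\hat a-a)v|\le\delta^{187\epsilon}.\tag{12}$$

*Drop before time $k$.* Let $i$ be the least integer with $b^{i/2}\le d$. Then $i\le k$ and $5^i\le5d^{-2\epsilon}$. The map $(z,a)\mapsto Df_a^i(z)$ has Lipschitz constant at most $C25^i$ on $Q\times[a_-,a_+]$. We have $\zeta_0=z_0+O(d)$, $\hat a=a+O(d)$, and $(1,g'(x))=U_0+O(d)$. So, by (C1),
$$|Df_{\hat a}^i(\zeta_0)(1,g'(x))|\le Cb^{i/2}+C25^id\le Cd^{1-4\epsilon}<\delta^{1/2}.\tag{13}$$

*Mass.* Apply Lemma 9 at the parameter $\hat a$, with $\eta=d^2$ and $t=n-k-q(\eta)$. This $t$ is positive for small $\delta$. By Lemma 7(c), the intervals $\omega$ to which Lemma 9 applies cover at least half of $J$. So the set of $u$ which, at time $n-k$, lie on one of the graphs $g$ of that lemma with $|x-u_0|\le d$, has measure at least
$$c\,d^{4\epsilon}\cdot d\ge c\,\delta^{1/2+53\epsilon}.$$
For these $u$, (12) gives the required position at time $n$, and (13) gives $\hat D_n(u)>\delta^{-1/2}$. ∎

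## 13 The lower bound (proof of Theorem 3(b)).

Fix $a\in K$ and a small $\delta$. Let ${\cal E}$ be the measure of Lemma 8. Let $B_{\hat a}$ be the disk with center $z_*+(\hat a-a)v$ and radius $2\delta^{187\epsilon}$.

A given point belongs to $B_{\hat a}$ only for $\hat a$ in an interval of length $4\delta^{187\epsilon}/|v|\le C\delta^{1+85\epsilon}$. Since ${\cal E}$ does not depend on $\hat a$, Fubini's theorem and (10) give
$$\int{\cal E}(B_{\hat a})\,d\hat a\le C\delta^{1+85\epsilon}\,{\cal E}(Q)\le C\delta^{3/2+62\epsilon}.$$
Hence
$${\cal E}(B_{\hat a})\le\delta^{1/2+54\epsilon}\tag{14}$$
for all $\hat a$ outside a set of measure at most $C\delta^{1+8\epsilon}\le\delta^{1+\epsilon}$.

Let $\hat a\in K$ satisfy (14) and $|\hat a-a|\le\delta$. Choose a smooth function $A$ supported in $B_{\hat a}$, with $0\le A\le1$, equal to $1$ on the concentric disk of half the radius. We may take $\|A\|_{C^j}\le C\delta^{-187j\epsilon}$ for $j\le r$. Apply (4) with $g=g_{\hat a}$, and use (10), (14) and Lemma 12:
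$$\rho_{\hat a}(A)-\rho_a(A)\ \ge\ c\,\delta^{1/2+53\epsilon}-\delta^{1/2+54\epsilon}-C\delta^{1-188\epsilon}\ \ge\ \tfrac c2\,\delta^{1/2+53\epsilon}.$$
Dividing by $\|A\|_{C^r}$ gives $\|\rho_{\hat a}-\rho_a\|_{-r}\ge c\,\delta^{1/2+240r\epsilon}$. This exceeds $\delta^{1/2+250r\epsilon}$ for small $\delta$. ∎

## 14 Typical observables (proof of Corollary 4).

Embed $Q$ in a large flat torus, with real trigonometric basis $(e_\nu)_{\nu\in{\bf Z}^2}$. Let $\xi_\nu$ be independent standard Gaussian variables, and put
$$B=\sum_\nu(1+|\nu|)^{-r-3}\xi_\nu e_\nu.$$
This series converges almost surely in $C^r$. For a signed measure $\lambda$ on $Q$, the variable $\lambda(B)$ is Gaussian. Its standard deviation is equivalent to the $H^{-r-3}$ norm of $\lambda$, and so is at least $c\|\lambda\|_{-(r+3)}$.

Fix $A_0\in C^r(Q)$ and $a\in K$, and put $A=A_0+B$. Apply Theorem 3(b) with $r+3$ in place of $r$. Note that $\beta\ge\frac12+250(r+3)\epsilon+\epsilon$. So, for each nonexceptional $\hat a$, the probability that $|\rho_{\hat a}(A)-\rho_a(A)|\le\delta^\beta$ is at most $C\delta^\epsilon$. The set
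$$S_\delta=\{\hat a\in K:\ |\hat a-a|\le\delta,\ |\rho_{\hat a}(A)-\rho_a(A)|\le\delta^\beta\}$$
has therefore expected measure at most $C\delta^{1+\epsilon}$. Summing over $\delta=2^{-j}$, we find that $2^j\,{\rm Leb}\,S_{2^{-j}}\to0$ almost surely. This is the density statement at $a$.

The event just considered is Borel in $(a,A)$, by Theorem 3(a). By Fubini's theorem it holds almost surely for almost every $a$. Since $A_0$ is arbitrary, the set of such observables is prevalent.

Finally, let $K'\subset K$ have positive measure. Almost every $a\in K'$ is a density point of $K'$. At such a point there are $\hat a\in K'$ arbitrarily close to $a$ with $|\rho_{\hat a}(A)-\rho_a(A)|>|\hat a-a|^\beta$. Since $\beta<1$, the difference quotients along $K'$ are unbounded. ∎

## 15 Discussion.

The exponents in Theorem 3 tend to $1/2$ as $\alpha$ and $b$ tend to $0$. In this limit, the prediction made in [18] for the interval is thus correct for Hénon attractors. The numerical constants have not been optimized.

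For fixed $b$ we have not determined the exact exponent, and we have not treated $C^\infty$ observables. The proof isolates one spike by a bump function whose radius is a small power of $\delta$, and this is why $b$ depends on $r$. A fixed smooth observable feels the whole Cantor set of spikes at once. We expect partial cancellation between them to raise the exponent by an amount comparable to the stable dimension, which is small here. We have not proved this. Our results say nothing about Hénon's values $a=1.4$, $b=0.3$, nor about the regime of stable dimension above $1/2$ considered in [19].

The special form of $f_a$ was used only through bounds on derivatives, the small Jacobian, the closeness to $x\mapsto1-2x^2$, and properties (A), (B), (C). The argument should therefore extend to the Hénon-like families of [15], [20], and so to attractors created by unfolding a dissipative homoclinic tangency. We have not written out this extension.
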